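\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\M}{\overline{\mathcal M}_{2,v}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
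\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Rees}{Rees}

\title[Properness of the moduli space of stable surfaces]{Properness of the moduli space of stable surfaces over $\mathbb Z[1/2]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, without assuming any reduction conjecture, that the moduli stack of stable surfaces of fixed volume is proper over $\Z[1/2]$. The closure of the locus of surfaces whose index is not divisible by $4$, which contains all canonical models of surfaces of general type, is proper over $\Z$. An example of index $4$ in characteristic $2$ shows that both statements are sharp. The main local result is that locally stable families of surfaces are Cohen--Macaulay in every residue characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The moduli stack of stable curves is proper over $\Z$ \cite{DM69}. Its analogue in dimension two, proposed by Koll\'ar and Shepherd-Barron \cite{KSB88}, is the stack $\M$ of stable surfaces of volume $v$. The objects of $\M$ are the flat projective families $X\to B$ whose geometric fibres are semi-log canonical (slc) surfaces with $K$ ample and $K^2=v$, and which satisfy \emph{Koll\'ar's condition}: each sheaf $\omega_{X/B}^{[m]}$ is flat and commutes with base change. In characteristic $0$ this stack is proper; see \cite{Kol23}.

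Away from characteristic $0$, the theory has been developed over $\Z[1/30]$. There $\M$ is separated and of finite type \cite{HK19,Pat17,BMP}. Building on Posva's gluing theory \cite{Pos21,Pos21b}, Arvidsson, Bernasconi and Patakfalvi \cite[Theorem 1.1]{ABP24} proved that it is proper over $\Z[1/30]$ if the locally stable reduction conjecture holds. Their argument needs klt threefold singularities to be Cohen--Macaulay. This is true for $p>5$ \cite{ABL22,BK23}, but it fails for $p=2,3,5$, even for terminal singularities \cite{Tot24}.

We remove the conjectural hypothesis and determine which primes have to be inverted. The \emph{index} of a stable surface is the Cartier index of its canonical divisor.

\begin{theorem}\label{main}
The stack $\M$ is a separated Artin stack of finite type over $\Z$ with finite diagonal. Moreover:
\begin{enumerate}
\item $\M$ is proper over $\Z[1/2]$;
\item the closure in $\M$ of the open substack of surfaces of index not divisible by $4$ is proper over $\Z$.
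\end{enumerate}
In particular, the closure of the locus of surfaces with canonical singularities is proper over $\Z$.
\end{theorem}

The proof has a local and a global part. In both, $R$ is a complete DVR with fraction field $K$ and algebraically closed residue field $k$ of characteristic $p>0$. Locally stable and stable families over $R$ are defined in Definition~\ref{def:ls}. Neither the $(S_2)$-condition on the special fibre nor Koll\'ar's condition is part of that definition.

\begin{theorem}\label{local}
Let $X$ be a locally stable family of surfaces over $R$.
\begin{enumerate}
\item $X$ is Cohen--Macaulay along $X_k$. Hence $X_k$ is $(S_2)$ and slc.
\item If $p\ne2$, or if the index of $X_K$ is not divisible by $4$, then $X$ satisfies Koll\'ar's condition along $X_k$.
\end{enumerate}
\end{theorem}

For $p>5$, part (1) is the main technical result of \cite{ABP24}, where the case $p\le5$ is left as a question. See also \cite[Question 8]{Kol22} and \cite[Section 2.1]{BP26}.

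\begin{theorem}\label{reduction}
For every $p$, a stable surface over $K$ extends, after a finite extension of $K$, to a unique stable family.
\end{theorem}

The exceptions in Theorems \ref{main} and \ref{local} are necessary.

\begin{theorem}\label{example}
In characteristic $2$ there is a stable family whose generic fibre has index $4$ and volume $53/2$, and which violates Koll\'ar's condition. Hence $\overline{\mathcal M}_{2,53/2}$ is not proper over $\mathbb F_2$.
\end{theorem}

Section \ref{sec:prelim} collects preliminaries. In Section \ref{sec:depth} we prove Theorem \ref{local}. We degenerate a bad point of the special fibre to a cone and rescale the family until its special fibre becomes a non-trivial deformation of negative weight of that cone. The new fibre compactifies to a del Pezzo surface, which we use to show that it again has a bad point. A comparison of Hilbert functions shows that this cannot continue forever. The rescaling is modelled on Langton's algorithm \cite{Lan75,AHH23} and on Pinkham's work \cite{Pin78}.

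In Section \ref{sec:red} we prove Theorems \ref{reduction} and \ref{main}. Each finite extension of $K$ has a log canonical model, and this model determines a lattice of pluricanonical forms. Boundedness of log canonical surfaces and the maximum modulus principle give an extension where this lattice is minimal, and there the special fibre is reduced. The lattices come from the weight functions of \cite{MN15,Tem16}. The principle that stable limits minimise a height appears in \cite{WX14}. Section \ref{sec:ex} contains the example.

\begin{remark}
We bypass the conjecture assumed in \cite{ABP24} rather than prove it in the form stated there. We do not treat moduli of pairs, or projectivity of the coarse space.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}

We keep $R$, $K$, $k$ and $p$ as above. We write $\pi$ for a uniformiser of $R$, and $R_L$, $\pi_L$ for the corresponding objects of a finite extension $L/K$. A \emph{family} is a flat quasi-projective $R$-scheme $X$ of pure relative dimension $2$, and $K_X$ is its relative canonical divisor. Statements about singularities of $X$ are meant near $X_k$. We follow \cite{Kol13} for singularities of pairs and adjunction, and we abbreviate Cohen--Macaulay to CM.

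For a reduced scheme $T$, let $T'$ be its $(S_2)$-ification and $\bar T$ its normalisation. Nodes are as in \cite[1.41]{Kol13}, so inseparable nodes are allowed. A singular Gorenstein point of codimension one is a node exactly when the conductor is reduced on the normalisation.

Let $T$ be a demi-normal surface over an algebraically closed field, with conductors $\bar C\subset\bar T$ and $C\subset T$. Then $\cO_T$ consists of the functions on $\bar T$ whose restriction to $\bar C$ generically descends to $C$. Over each component of $C$, the map $\bar C^\nu\to C^\nu$ is either the quotient by an involution or, in characteristic $2$, the Frobenius. A section of $m(K_{\bar T}+\bar C)$ lies in $\omega_T^{[m]}$ exactly when its residue is \emph{admissible}. In the first case this means that the involution multiplies it by $(-1)^m$. In the second it means that it lies in $k(C)(dw)^m$, where $w$ is a coordinate on $\bar C$. If $K_T$ is $\Q$-Cartier, the involution preserves the different. See \cite[Chapter 5]{Kol13} and \cite{Pos21}.

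\begin{definition}\label{def:ls}
A family $X$ is \emph{locally stable} if $X$ is $(S_2)$, $X_k$ is reduced, $X_k'$ is slc and $K_X$ is $\Q$-Cartier. It is \emph{stable} if moreover it is projective and $K_X$ is ample.
\end{definition}

These conditions are preserved by extensions of $R$. By Lemma \ref{inv} below, they amount to the usual requirement that $(X,X_k)$ be slc. Koll\'ar's condition holds at a closed point $x\in X_k$ exactly when all $\omega_X^{[m]}$ are CM at $x$.

If a family $X$ is $(S_2)$, the punctured spectrum of $\widehat\cO_{X_k,x}$ is connected, by the connectedness theorems of Hartshorne and Grothendieck. Hence $((X_k)_{\rm red})'\to X_k$ is a universal homeomorphism.

\subsection{Semi-log canonical surface singularities}\label{ss:types}

By the classification in \cite[Section 3.3]{Kol13}, an slc surface germ $(T,x)$ over $k$ has one of the following four types.

\begin{enumerate}
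\item[(a)] $T$ is smooth or a cyclic quotient singularity.
\item[(b)] $T$ is klt and its resolution graph is a star. The three branches have determinants $(2,2,n)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. In the last three cases the index is prime to $2$, $6$ and $30$ respectively; it is determined by the graph, so it can be read from \cite{Bri68}.
\item[(c)] $T$ is not normal and $(\bar T,\bar C)$ is plt. There are one or two points over $x$, and at each the pair is formally $(\A^2,\text{axis})/\mu_n$, with the same $n$. If there is only one point we call $T$ a \emph{fold}.
\item[(d)] Every point over $x$ is an lc centre of $(\bar T,\bar C)$.
\end{enumerate}

In type (d), suppose first that $T$ is normal with a unique lc place. Then it is simple elliptic, or a star of type $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. Otherwise, each point over $x$ is either a smooth point of $\bar T$ at which $\bar C$ has a node, or its minimal resolution is a chain or cycle of rational lc places, possibly with a pair of $(-2)$-curves attached at one or both ends. The index in type (d) divides $2$, except for $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$, where it is $3$, $4$ and $6$.

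By \cite{Har98}, the following germs are strongly $F$-regular: type (a); $(2,2,n)$ for $p>2$; $(2,3,3)$ and $(2,3,4)$ for $p>3$; and $(2,3,5)$ for $p>5$.

We write $[b_1,\dots,b_r]$ for a chain of rational curves with self-intersections $-b_i$. The \emph{type} of a closed point of a locally stable family is its type on $X_k'$.

We use the cone and contraction theorems for surfaces \cite{Tan18} and the rationality of klt log del Pezzo surfaces \cite{Tan15}. We also use the \emph{connectedness theorem} \cite[Theorem 5.2]{Tan18}: if $(W,\Delta)$ is a surface pair and $-(K_W+\Delta)$ is nef and big over the base of a contraction, then the non-klt locus meets each fibre in a connected set.

\subsection{Log canonical models and inversion of adjunction}

Projective log resolutions of families exist by \cite{CP19}; see \cite[Section 2]{BMP}. We need the following case of the MMP. It is due to Hacon and Witaszek over curves \cite[Theorem 1.6]{HW22}, and to Takamatsu and Yoshikawa over excellent Dedekind schemes \cite{TY23}.

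\begin{theorem}\label{mmp}
Let $(Y,\Delta)$ be a $\Q$-factorial dlt pair on a family, with $\operatorname{Supp}Y_k\subset\lfloor\Delta\rfloor$. Let $Y\to Z$ be a projective morphism to a quasi-projective $R$-scheme. Then, near $Z_k$, one can run a $(K_Y+\Delta)$-MMP over $Z$ which ends with a minimal model or a Mori fibre space.
\end{theorem}

There is no restriction on $p$ here. As $Y_k$ is principal and lies in the boundary, the construction of the flips reduces to the case where two components of the reduced boundary have opposite signs on the flipping ray, and such flips exist for all $p$. We record two standard consequences.

\begin{lemma}\label{inv}
Let $X$ be a normal family with $X_k$ reduced, and let $\Delta\geq0$ be a horizontal $\Q$-divisor with $K_X+\Delta$ $\Q$-Cartier. If the normalisation of $X_k$ with its different is lc, then $(X,\Delta+X_k)$ is lc near $X_k$.

Consequently, if $X$ is a locally stable family, then $(X,X_k)$ is slc, and $X_{\bar K}$ is slc at the points specialising to $X_k$.
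\end{lemma}

\begin{proof}
On a log resolution, let $\Gamma$ be the reduced exceptional divisor plus the strict transform of $\Delta+X_k$, with coefficients truncated at $1$. Let $f\colon Y\to X$ be a minimal model of this pair over $X$, and write
\[
K_Y+\Gamma+B=f^*(K_X+\Delta+X_k).
\]
By the negativity lemma, $B\ge0$ and its support is a union of fibres of $f$. Also $\operatorname{Supp}B\subset\lfloor\Gamma\rfloor$. If $B$ meets $Y_k$, it therefore meets the strict transform of $X_k$, and it does so in a curve because $Y$ is $\Q$-factorial. This curve has coefficient greater than $1$ in the crepant different, a contradiction.

For the last assertion, apply this to the normalisation of $X_{R_L}$ and its conductor, for every finite $L/K$. Note that $X$ is Gorenstein in codimension one, because $X_k$ is.
\end{proof}

\begin{proposition}\label{lcmodel}
Let $(X,D)$ be a projective lc surface pair over $K$, with $D$ reduced and $K_X+D$ ample. There is a unique normal projective model $\cX$ over $R$ such that $(\cX,\mathcal D+(\cX_k)_{\rm red})$ is lc with ample log canonical divisor. Here $\mathcal D$ is the closure of $D$.
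\end{proposition}

\begin{proof}
Take a log resolution of any projective model. As boundary take the reduced special fibre, the strict transform of $D$ and the exceptional divisors. Theorem \ref{mmp} gives a minimal model $(Y,\Delta)$ over $R$.

On $Y_K$ the divisor $K_Y+\Delta$ is the pull-back of $K_X+D$. On $((Y_k)_{\rm red})'$ it is a nef slc log canonical divisor, hence semi-ample \cite{Tan16}. Semi-ampleness descends along finite universal homeomorphisms in characteristic $p$ \cite[Lemma 1.4]{Kee99}, so $K_Y+\Delta$ is semi-ample on both fibres. It is therefore semi-ample \cite{CT20,Wit21}. The required model is the $\Proj$ of the log canonical ring.
\end{proof}

\subsection{Riemann--Roch corrections}\label{ss:rr}

Let $(T,x)$ be an slc germ. Choose a projective slc surface $Z$ which contains it and is Gorenstein elsewhere: compactify $(\bar T,\bar C)$, resolve away from $x$, and glue the conductor again. Put
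\[
c_x(m)=\chi(Z,\omega_Z^{[m]})-\chi(\cO_Z)-\tbinom m2K_Z^2 .
\]
Riemann--Roch for Cartier divisors shows that $c_x$ is periodic, with the index as a period. Serre duality gives $c_x(m)=c_x(1-m)$. Thus $c_x(0)=c_x(1)=0$, and $c_x=0$ if the index is at most $2$.

The function $c_x$ is local. More precisely, let $L_m$ be sheaves on any projective surface which equal $\omega^{[m]}$ near finitely many slc points $P$ and are the powers of a line bundle away from them. Then $\chi(L_m)-\sum_Pc_P(m)$ is a polynomial in $m$. To see this, compare $L_m$ with the powers of a line bundle on a modification centred at the points $P$.

If $T$ is rational with minimal resolution $\mu\colon\widetilde T\to T$, and $F=\{m\mu^*K_T\}$, then
\[
c_x(m)=\tfrac12F\cdot(F+K_{\widetilde T})+\length R^1\mu_*\cO(\lfloor m\mu^*K_T\rfloor).
\]
This depends only on the resolution graph, and not on the characteristic. We need three values:
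\begin{equation}\label{values}
c_x(2)=
\begin{cases}
-1/3&\text{for the graph }[3],\\
-j/3&\text{for $(3,3,3)$ with $j$ branches }[2,2],\\
-j/2&\text{for $(2,4,4)$ with $j$ branches }[2,2,2].
\end{cases}
\end{equation}
The $R^1$-term vanishes in these cases. For the two stars, filter by the order along the central curve $E$. The graded pieces are $\lfloor 2(K_E+\Diff)-nE|_E\rfloor$ for $n\ge0$, and they have degree at least $-1$.

\begin{lemma}\label{defect}
Let $X$ be a CM locally stable family and $x\in X_k$ a closed point. Let $\delta_m(x)$ be the length at $x$ of the cokernel of $\omega_X^{[m]}|_{X_k}\hookrightarrow\omega_{X_k}^{[m]}$. Then
\[
\delta_m(x)=c_x(m)-\sum_Pc_P(m),
\]
where $P$ runs through the closed points of $X_{\bar K}$ specialising to $x$. Koll\'ar's condition holds at $x$ if and only if all $\delta_m(x)$ vanish.
\end{lemma}

\begin{proof}
Shrink $X$ so that its non-Gorenstein locus is contained in the union of $x$ and finitely many horizontal curves through $x$. These curves are finite over $R$. Choose a flat projective compactification on which $\omega_X$ extends to a sheaf that is invertible at infinity. This extends each $\omega_X^{[m]}$ to a flat sheaf, which has the same Euler characteristic on both fibres. So the two sides of the formula differ by a polynomial in $m$. Both are periodic and vanish at $m=0$, hence they are equal. The last assertion is clear.
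\end{proof}

\section{Depth of locally stable families}\label{sec:depth}

\subsection{Points controlled by the absolute integral closure}

The first case of the next lemma is a known consequence of the theory of big CM algebras; compare \cite{MSTWW,BMP}.

\begin{lemma}\label{plus}
Let $X$ be a normal family with $X_k$ reduced, and let $T$ be the germ of $X_k'$ at a closed point $x$. Suppose that either $T$ is strongly $F$-regular, or $T$ has type {\rm(c)} and is not a fold if $p=2$. Let $D$ be a $\Q$-Cartier Weil divisor which is Cartier along $X_k\setminus\{x\}$. Then $\cO_X(D)$ is CM at $x$.
\end{lemma}

\begin{proof}
We work over $\cO=\widehat\cO_{X,x}$. Its absolute integral closure satisfies $H^2_x(\cO^+)=0$ by \cite{HH92,Bha20}. Move $D$ so that it contains no component and no double curve of $T$, and write $nD=\dv(g)$. Multiplication by $g^{1/n}$ embeds $L=\cO(D)$ into $\cO^+$.

Put $L_T=\cO_T(D|_T)$. As $H^2_x(L)$ has finite length, by Nakayama's lemma it suffices to show that $H^2_x(L)\to H^2_x(L/\pi L)=H^2_x(L_T)$ is zero. For this we find a map $L_T\to M$, injective on $H^2_x$, such that $L\to M$ factors through $\cO^+$.

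If $T$ is strongly $F$-regular, take $M=\cO^+/\mathfrak p=\cO_T^+$, where $\mathfrak p$ is a minimal prime over $\pi$. Every finite extension of $\cO_T$ splits. Twisting a splitting by $D|_T$ shows that $L_T\to M$ is a colimit of split injections.

Now let $T$ have type (c), with double curve $C$. Choose a prime $\mathfrak q\subset\cO^+$ over $C$, and primes $\mathfrak p_1,\mathfrak p_2\subset\mathfrak q$ over the two geometric branches of the node. Put $\bar L=\cO_{\bar T}(D|_{\bar T})$, and let $M$ be the kernel of the difference map in the diagram
\[
\begin{array}{ccccccccc}
0&\to&L_T&\to&\bar L&\to&Q&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&M&\to&\cO^+/\mathfrak p_1\oplus\cO^+/\mathfrak p_2&\to&\cO^+/\mathfrak q=\cO_C^+&\to&0.
\end{array}
\]
The middle terms have $H^1_x=0$. The middle arrow is injective on $H^2_x$, as in the previous paragraph, because $\bar T$ is toric. So it suffices to show that $H^1_x(Q)\to H^1_x(\cO_C^+)$ is injective. Since $Q$ is free of rank one over the DVR $\cO_C$, this means that the image of $Q$ contains an element of valuation less than $1$.

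On each branch of $\bar T$ there is a toric section $s$ of $\bar L$ with $(\dv s+D)\cdot\bar C<1$. This settles the case of two points over $x$. For a fold with $p\neq2$, let $w$ be an anti-invariant uniformiser of $\bar C$. The restriction of $\bar L$ to $\bar C$ is generated by some $w^j$. Both $w^jg^{1/n}$ and $w^{j+1}g^{1/n}$ have valuation less than $1$, and the one with odd exponent lies in the image of $Q$.
\end{proof}

\begin{corollary}\label{rigid}
Let $X$ be a normal family with $X_k$ reduced, and let $D\geq0$ be a horizontal Weil divisor with $K_X+D$ $\Q$-Cartier. If $(X_k',D|_{X_k'})$ is formally $(\A^2,\text{\rm axis})/\mu_n$ at $x$, then $(X,D)$ is formally $(\A^2_R,\text{\rm axis})/\mu_n$, with the same weights.
\end{corollary}

\begin{proof}
By Lemma \ref{plus}, the sheaves $\cO_X(j(K_X+D))$ restrict to reflexive sheaves on $X_k=X_k'$. So $K_X+D$ has index $n$, and the special fibre of an index one cover is an index one cover of the toric pair. For any choice of trivialisation, its maximal ideal is generated by the two toric coordinates. Lift them to $\mu_n$-eigenfunctions, one of which defines the preimage of $D$.
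\end{proof}

\begin{corollary}\label{easy}
A locally stable family satisfies Koll\'ar's condition at every point where $X_k'$ is strongly $F$-regular, and at every point of type {\rm(c)} other than a fold with $p=2$.
\end{corollary}

\begin{proof}
By Lemma \ref{plus} we may assume that $x$ has type (c) and that $X$ is not normal. The conductor of $X$ then contains the double curve of $X_k$. Since the normalisation $(\bar X,\bar D+\bar X_k)$ is lc, $\bar X_k$ is regular in codimension one, and Corollary \ref{rigid} applies to $(\bar X,\bar D)$.

Hence $\bar L=\cO(m(K_{\bar X}+\bar D))$ is CM, and its residues form an invertible sheaf $M$ on the smooth surface $\bar D$. The quotient $\bar L/\omega_X^{[m]}$ is $M$ modulo its admissible sections. After completion this is a direct summand of $M$, because either $p\ne2$ or the involution exchanges two components. So it has depth $2$, and $\omega_X^{[m]}$ has depth $3$.
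\end{proof}

\subsection{Degeneration to a cone}

\begin{setting}\label{set:cone}
Let $X$ be a locally stable family and $x\in X_k$ a point of type (b), (c) or (d). Let $T$ be the germ of $X_k'$ at $x$, and put $\delta(x)=\length(\cO_T/\cO_{X_k,x})$. We define a partial resolution $\rho\colon S\to\bar T$, and write $\widetilde C$ for strict transforms of $\bar C$.
\begin{itemize}
\item In type (b), extract the central curve.
\item In type (c), at each point over $x$ extract the curve of the minimal resolution that meets $\widetilde C$. If the point is smooth, blow it up.
\item In type (d), if $T$ is normal with a unique lc place, extract that place. Otherwise, blow up the smooth points over $x$, and at the singular ones extract the curves of the minimal resolution on which $K+\widetilde C$ is positive. These curves are lc places.
\end{itemize}
Let $E=\sum E_j$ be the reduced exceptional divisor. Then $-E$ is $\rho$-ample, $(S,\widetilde C+E)$ is lc, and $\widetilde C$ meets $E$ transversally at smooth points of $S$. We have
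\[
K_S+\widetilde C+(1-a)E=\rho^*(K_{\bar T}+\bar C)
\]
for some $a\ge0$, and $a=0$ exactly in type (d). Put $d=-E^2$. Fix an even $N$ with $NE$ Cartier, taking $N=12$ in type (d).

The function $\nu=\min_j\ord_{E_j}$ filters $\cO_{\bar T}$ and its subrings. Put $G=\gr\cO_{X_k,x}$ and $\cE=\Proj G$.
\end{setting}

\begin{lemma}\label{cone}
In Setting \ref{set:cone} the following hold.
\begin{enumerate}
\item $\Spec G$ is a reduced surface, at worst nodal in codimension one. Its normalisation, with the conductor as boundary, is the disjoint union of the cones over $(E_j^\nu,\Diff)$ polarised by $-E$. These pairs are lc, and the conductor lines are free $\Gm$-orbits.
\item $H^1(\cE,\cO(n))=0$ for $n>0$, and $\gr\cO_T=G'=\bigoplus_{n\geq0}H^0(\cE,\cO(n))$. In particular, $\cE$ is connected and $\length(G'/G)=\delta(x)$.
\item If $N$, $d$ and $\delta(x)$ are bounded, there are finitely many possible Hilbert functions of $G$.
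\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the normal Rees degeneration $\Spec\bigoplus_{n\in\Z}\rho_*\cO_S(-nE)u^{-n}$. Its fibre $\Spec\gr\cO_{\bar T}$ at $u=0$ is reduced, and the normalised components are the cones in the statement. Let $\sigma$ generate $\omega_T^{[m]}$. In coordinates at a general point of $E_j$ we have $\sigma=z^{m(a-1)}(dz\wedge dy)^m$ up to a unit. Substituting $z=uz'$ shows that
\begin{equation}\label{lead}
u^{-ma}\sigma\text{ generates }\omega^{[m]}\text{ at the generic points of }\{u=0\},
\end{equation}
and that its restriction is induced by the residue of $\sigma$ on $E_j$. This identifies the boundaries. The cones are lc, since $(E_j^\nu,\Diff)$ is lc with anti-nef log canonical divisor.

In types (b) and (c) the fibre is smooth away from the vertices. In type (d) the degeneration, with the fibre and the transform of $\bar C\times\A^1$ as boundary, is crepant to the lc pair $(\bar T\times\A^1,\bar C\times\A^1+\bar T\times0)$. So the fibre is at worst nodal in codimension one.

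In large degrees, $\nu$ induces the order of vanishing on the branches of $\bar C$. Hence, away from the vertex, $\Spec G$ is obtained by pinching the corresponding lines along a map of degree two, which creates nodes. Also $\gr\cO_{\bar T}$ is finite over $G$, so $G$ is finitely generated. The conductor lines lie over the points where the different has coefficient $1$. The graphs in Section \ref{ss:types} show that $E|_{E_j^\nu}$ is integral at these points, so the lines are free orbits.

(2) The dual of $H^1(\cE,\cO(n))$ is the part of $\omega_G$ of degree $-n$. It embeds into the sections of the divisors $\lfloor K_{E_j^\nu}+\Diff+nE|_{E_j^\nu}\rfloor$, which have negative degree for $n>0$.

On the blow-up $\beta$ of the filtration of $\cO_{X_k,x}$ we have $\cO(n)/\cO(n+1)=\cO_\cE(n)$. Descending induction gives $R^1\beta_*\cO(n)=0$ for $n>0$. So the finite extension $\beta_*\cO$ of $\cO_{X_k,x}$ has associated graded ring $G'$. It is therefore $(S_2)$, and it equals $\cO_T$.

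(3) For $n>0$ we have $\dim G'_{n+N}=\dim G'_n+Nd$ and $\dim G'_n\le(n+N)d$. This leaves finitely many Hilbert functions for $G'$.

The curve $\cE$ is elliptic, or a chain or cycle of rational curves. So $G'_e$ has no base points when $e$ is a positive multiple of $2N$. The Koszul complex of a pencil and (2) give $G'_n=G'_eG'_{n-e}$ for $n>2e$. The rings $G$ and $G'$ differ in at most $\delta=\delta(x)$ degrees. If $n>4N(2\delta+1)$, we can thus choose $e\le2N(2\delta+1)$ so that they agree in degrees $e$ and $n-e$. Hence $G_n=G'_n$.
\end{proof}

\subsection{Rescaling a family}

For an algebra $A$ filtered by a degree function, we put $\Rees A=\bigoplus_nA_{\le n}t^n$.

\begin{proposition}\label{rescale}
In Setting \ref{set:cone}, after shrinking $X$ and extending $R$, one of the following holds.
\begin{enumerate}
\item[(I)] There are a section $P$ through $x$ and a filtration of $\cO_X$, given by weighted coordinates along $P$, whose associated graded ring is a flat lift of $G$ to $R$.
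\item[(II)] There is a locally stable family $X^+$ with generic fibre $X_K$ and special fibre $\Spec A$. The algebra $A$ has a degree filtration with $\gr A=G$, and this filtration is not induced by a grading of $A$.
\end{enumerate}
In case {\rm(II)}, let $W$ be the normalisation of $\Proj\Rees A$, with conductor $C$ and divisor at infinity $H$. Then $H$ is reduced and ample, $(W,C+H)$ is lc, and
\[
H^2=d,\qquad K_W+C+(1+a)H\sim_\Q0.
\]
Every component $\Gamma$ of $C$ satisfies $H\cdot\Gamma\ge1$.

Suppose that $\Spec G$ has an isolated singularity. Then a singular point of $X_{\bar K}$ specialises to $x$ only if it equals $P$ in case {\rm(I)}, and exactly when it specialises to a point of $\Spec A$ in case {\rm(II)}.
\end{proposition}

\begin{proof}
Write $X=\Spec R[z_1,\dots,z_l]/I$, where the $z_i$ vanish at $x$, are non-zero in $\cO_{X_k,x}$, and have initial forms generating $G$. Give $z_i$ the weight $w_i=\nu(z_i)$. Then $G=k[z]/J$, where $J$ is generated by homogeneous elements $f_j$ of weights $d_j$. Choose $F_j\in I$ whose reductions are $f_j$ plus terms of higher weight. We may assume that $\omega_X^{[m]}$ has a generator $\sigma$.

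\emph{Step 1: choice of coordinates.} Let $U$ be the unipotent group generated by the substitutions $z_i\mapsto z_i+(\text{terms of weight}<w_i)$ and the operations $F_j\mapsto F_j+\sum_i h_{ji}F_i$, where $h_{ji}$ has weight less than $d_j-d_i$. As a scheme, $U$ is an affine space, positively graded by the drop in weight.

The orbit $O=U_k\cdot f$ is a smooth $\Gm$-invariant subvariety of the space of tuples $(f_j+\text{terms of lower weight})$. Choose coefficients $\gamma_1,\dots,\gamma_q$ of such lower terms which are local coordinates on $O$ at $f$. Since $\Gm$ contracts $O$ to $f$, we have
\begin{equation}\label{slice}
O\cap\{\gamma_1=\dots=\gamma_q=0\}=\{f\}.
\end{equation}
The homogeneous functions $g\mapsto\gamma_i(g\cdot f)$ on $U_k$ vanish exactly on the stabiliser, which has codimension $q$. So they form a regular sequence. They are the lowest forms of the reductions of the functions $g\mapsto\gamma_i(g\cdot F)$ on $U_R$. The zero scheme of the latter is therefore flat over $R$ at the identity of $U_k$. After extending $R$, it has a section through that point. Applying this section, we may assume that $\gamma_i(F)=0$ for all $i$.

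\emph{Step 2: rescaling.} Choose a basis of $J$ consisting of elements $z^\alpha f_j$, and monomials giving a basis of $G$. These monomials and the corresponding $z^\alpha F_j$ form a topological basis of $R[[z]]$. As $X$ is flat, the $z^\alpha F_j$ form a topological basis of $IR[[z]]$. If no $F_j$ has a term of weight less than $d_j$, this gives (I), with $P=\{z=0\}$.

Otherwise, after extending $R$, there is a non-unit $\tau\in R$ of maximal valuation such that all $\tau^{-d_j}F_j(\tau^{w}z)$ have integral coefficients. Their reductions $\bar F_j$ are $f_j$ plus terms of lower weight, and $\bar F\ne f$. Let $X^+$ be the closure of $X_K$ in the coordinates $z_i/\tau^{w_i}$. Expanding elements of $I$ in the above basis, we see that the ideal of $X^+_k=\Spec A$ is spanned by the $z^\alpha\bar F_j$. Hence $\gr A=G$. In particular, $A$ is reduced and Gorenstein in codimension one, and $X^+$ is $(S_2)$.

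A grading inducing the filtration would give an isomorphism $A\simeq G$ which is the identity on $\gr$. Then $\bar F\in O$, contradicting \eqref{slice}.

\emph{Step 3: the canonical class.} Let $B=\Spec R[u,t]/(ut-\tau)$, and let $\cX\subset\A^l_B$ be the closure of $\{u\ne0,\ u^wz\in X\}$. The slice $t=1$ is $X^+$. The locus $t=\pi=0$ contains the Rees degeneration of $X_k$, and the locus $u=\pi=0$ contains $\Spec\Rees A$.

The polynomials $u^{-d_j}F_j(u^wz)$ have coefficients in $\cO_B$, vanish on $\cX$, and restrict to $f_j$ over the origin of $B$. So the fibre of $\cX$ over the origin is $\Spec G$. At a smooth point $\xi$ of $\Spec G$, some $l-2$ of these polynomials define a smooth $B$-scheme which contains $\cX$ and has the same dimension. Thus $\cX\to B$ is smooth at $\xi$.

Near $\xi$, the divisor of $\sigma$ is supported on the prime divisor $\{u=\pi=0\}$, so it is a rational multiple of $\dv(u)$. Restricting to $t=\pi=0$ and using \eqref{lead}, we find that $u^{-ma}\sigma$ is a generator at $\xi$. Every component of $\Spec\Rees A$ contains such a point. Hence $\tau^{-ma}\sigma$ generates $\omega_{X^+}^{[m]}$. If $\sigma_A$ is its restriction to $\Spec A$, then $t^{ma}\sigma_A$ generates $\omega^{[m]}$ on $\Spec\Rees A$.

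By Lemma \ref{cone}, the $(S_2)$-ification of $\Spec\Rees A$ therefore gives a locally stable family over $k[[t]]$. Lemma \ref{inv} and the $\Gm$-action show that $\Spec A'$ is slc and that $(W,C+H)$ is lc. So $X^+$ is locally stable. The form $\sigma_A$ has a pole of order $m(1+a)$ along $H$, which gives the formula for $K_W$. The cone over a component $\Gamma$ of $C$ meets $t=0$ in conductor lines. These are free orbits, so $H$ is Cartier at the corresponding points and $H\cdot\Gamma\ge1$.

\emph{Step 4: singular points.} Points specialising to $\Spec A$ specialise to $x$. Conversely, take a point $z$ which specialises to $x$ but is not integral on $X^+$. Choose $u$ of maximal valuation with $u^{-w}z$ integral. Then $(u,\tau/u,u^{-w}z)\in\cX$ specialises to a point of $\Spec G$ other than the vertex. There $\cX\to B$ is smooth, so $z$ is a smooth point of $X_{\bar K}$. In case (I) the same argument applies to any $z\ne0$, using a $\tau$ of large valuation.
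\end{proof}

We now compare $x$ with a closed point $y\in\Spec A$. The data of Setting \ref{set:cone} for $(X^+,y)$ carry the subscript $y$.

\begin{lemma}\label{compare}
Suppose that we are in case {\rm(II)} and that $y$ is not of type {\rm(a)}.
\begin{enumerate}
\item If $x$ has type {\rm(b)}, so does $y$. If $x$ has type {\rm(c)}, then $y$ has type {\rm(b)} or {\rm(c)}.
\item If both have type {\rm(b)}, then $\nu_y(f)/a_y\le\deg(f)/a$ for all non-zero $f\in A$.
\item If both have type {\rm(c)}, then either the normalisation is singular over $x$ and smooth over $y$, or else the normalised pairs are formally isomorphic and $\nu_y\le\deg$.
\item If both have type {\rm(d)}, then $d_y\le d$. If equality holds, then $\nu_y\le\deg$.
\end{enumerate}
Moreover, if $A$ is normal, then $W$ is klt.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the normalisation of $\Spec\Rees A$. Let $\widehat W\to W$ extract $E_y$, and let $\widehat C$ be the strict transform of $C$. We will use the following observation. If $H-E_y$ is nef and has square zero on every component of $\widehat W$, then $\nu_y\le\deg$. Indeed, on a component where $f\ne0$, intersect $H-E_y$ with the effective divisor $\dv(f)+\deg(f)H-\nu_y(f)E_y$.

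(1) In type (b) the ring $G$ is regular in codimension one, hence so is $A$. If $a>0$, the vertices of the normalised cone are not lc centres. Choose $f\in A$ vanishing at $y$, with a general leading form of large degree. Lemma \ref{inv}, applied to $\mathcal W$, shows that $(W,C+\varepsilon\dv f)$ is lc over $y$ for small $\varepsilon>0$. So $y$ is not of type (d).

(2) Let $m_1,m_2,m_3$ be the determinants of the branches of $x$. Then $ad=\sum1/m_i-1$, and this is at most $1/m_i$ for each $i$. Let $f_n\in G_n$ be the leading form of $f$. The divisor $\frac an\dv f_n$ makes the central curve an lc place of the cone, and it adds a divisor of degree $ad$ to the different. The coefficients stay at most $1$, so the resulting pair is lc. By Lemma \ref{inv}, $(W,\frac an\dv f)$ is lc at $y$. Evaluating on $E_y$ gives the inequality.

(3) The conductor of $\Rees A$ contains the only double line of $\Spec G$. So Corollary \ref{rigid} applies at each vertex of $\mathcal W$. Hence each component of $W\setminus H$ has at most one singular point, and this point is of the same kind as the corresponding point of $(\bar T,\bar C)$. This gives the dichotomy.

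The corollary also shows that the cone over $C$ is $\Q$-Cartier. So on a component with $H^2=d_i$, the curve $C$ is irreducible, $C\cdot H=1$ and $C\equiv H/d_i$. In the second alternative $E_y^2=-d_i$ and $\widehat C\cdot E_y=1$. Thus $\widehat C\equiv(H-E_y)/d_i$ has square zero and is nef. The observation applies.

(4) We have $K_{\widehat W}+\widehat C+H\equiv-E_y$. Let $\Gamma$ span an extremal ray with $E_y\cdot\Gamma>0$. Then $\Gamma$ meets both of the disjoint divisors $E_y$ and $H$, and it lies in neither. There are three possibilities.
\begin{itemize}
\item The ray defines a fibration. A general fibre has $(\widehat C+H+E_y)$-degree $2$, so it meets $H$ and $E_y$ once each.
\item The ray is birational and $\Gamma\subset\widehat C$. By adjunction $\Gamma$ has at most two points on $H+E_y$. So $E_y\cdot\Gamma=1\le H\cdot\Gamma$.
\item The ray is birational and $\Gamma\not\subset\widehat C$. Then the non-klt locus of $(\widehat W,\widehat C+H+E_y)$ meets $\Gamma$ in a finite set with at least two points. This contradicts the connectedness theorem.
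\end{itemize}
By the cone theorem for $(\widehat W,\widehat C+H)$, the divisor $H-E_y$ is nef. Its square is $d-d_y$, and the observation applies if this is zero.

Finally let $A$ be normal, so that $C=0$. Since $(W,H)$ is lc, $W$ is klt along $H$. Suppose that some $y$ has type (d). Then so does $x$, and by the list above $\widehat W\to B$ is a fibration with irreducible fibres and disjoint sections $E_y$ and $H$. Write $k(W)=k(B)(z)$, where the horizontal part of $\dv z$ is $E_y-H$.

For each fibre, some function $gz^q$ with $g\in k(B)$ and $q>0$ has divisor $q(E_y-H)$ near that fibre. It is thus non-constant on the fibre, so the valuation of the fibre is monomial in $z$. The ring $A$ is cut out in $k(B)[z]$ by these valuations. Hence it is graded by the degree in $z$, which is the order of the pole along $H$. This contradicts (II).
\end{proof}

\begin{proposition}\label{terminate}
There is no infinite sequence $(X_i,x_i)$ as in Setting \ref{set:cone} in which each $X_{i+1}=X_i^+$ is obtained from $(X_i,x_i)$ by case {\rm(II)}.
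\end{proposition}

\begin{proof}
By Lemma \ref{compare}, after discarding finitely many terms, all $x_i$ have the same type. In type (c) we may assume that the normalised pair is constant. In type (d) we may assume that $d\in\frac1{12}\Z_{>0}$ is constant. Put $\lambda=a$ in type (b) and $\lambda=1$ otherwise. For real $s\geq0$ define
\[
h_x(s)=\length\big(\cO_{X_k,x}/\{\nu>\lambda s\}\big)=\dim A_{\le\lambda s}.
\]
Let $x$ and $y$ be consecutive points of the sequence. By Lemma \ref{compare}, the map
\[
A_{\le\lambda s}\to\cO_{X_k^+,y}/\{\nu_y>\lambda_ys\}
\]
is injective, so $h_x\le h_y$. If equality held for all $s$, the spaces $A_{\le\lambda s}\cap\{\nu_y\ge\lambda_ys\}$ would form a grading inducing the filtration. Hence the functions $h_{x_i}$ are pairwise distinct.

On the other hand, $\gr A'\subset G'$ gives $\delta(y)\le\delta(x)$. In type (b), the inequality $h_x\le h_y$ shows that $a^2d$ does not decrease. The number $4/(a^2d)$ is the order of the small subgroup of $GL_2(\mathbb C)$ whose quotient has the same resolution graph. So only finitely many graphs occur. In every type, then, $\lambda$, $N$, $d$ and $\delta$ take finitely many values. This contradicts Lemma \ref{cone}(3).
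\end{proof}

\subsection{The $(S_2)$-condition on the special fibre}

\begin{lemma}\label{h1}
In case {\rm(II)} of Proposition \ref{rescale}, if $A$ is $(S_2)$, then $\delta(x)=0$.
\end{lemma}

\begin{proof}
The surface $Z=\Proj\Rees A$ is connected and slc, and $-K_Z$ is ample. We claim that $H^1(\cO_Z)=0$. If $A$ is normal, then $Z$ is a klt del Pezzo surface by Lemma \ref{compare}. It is thus rational with rational singularities, and the claim holds.

Otherwise each component $W_i$ of $W$ has a conductor $C_i\ne0$. By the connectedness theorem, $C_i$ is connected and $W_i$ is klt away from it. So $(W_i,(1-\varepsilon)C_i)$ is klt log del Pezzo, and $H^1(W,\cO(-C))=0$.

By adjunction, each component of $C^\nu$ is rational and has at most one point where the different has coefficient $1$. The singular points of $C$ are among these points, and the gluing preserves them. So the conductor $D\subset Z$ is a connected seminormal union of rational curves, and each component of $D^\nu$ has at most one point over $\operatorname{Sing}D$. Hence $H^1(\cO_D)=0$. As $\cO_W(-C)$ is the ideal of $D$, the claim follows.

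Now use the exact sequences
\[
0\to\cO_Z(n-1)\to\cO_Z(n)\to\cO_\cE(n)\to0.
\]
By Lemma \ref{cone}(2) they give $H^1(\cO_Z(n))=0$ for all $n\ge0$. So $H^0(\cO_Z(n))\to G'_n$ is surjective. Since $G$ is reduced, the degree of an element of $A$ is its largest pole order along $H$. Thus $H^0(\cO_Z(n))=A_{\le n}$, and $G=G'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(1)]
Suppose that $\delta(x)>0$. By Corollary \ref{easy}, $x$ is not of type (a). Apply Proposition \ref{rescale}.

In case (I), let $G_K$ be the generic fibre of the lift of $G$. For $n>0$ the groups $H^1(\cO(n))$ vanish on both fibres, so $h^0(\cO(n))$ is the same on both. Apply the second paragraph of the proof of Lemma \ref{cone}(2) to the $(S_2)$ local ring $\cO_{X_K,P}$. It gives $(G_K)_n=H^0(\cO(n))$. Thus $\dim G_n=\dim G_n'$ for all $n$, contradicting $\delta(x)>0$.

So we are in case (II), and by Lemma \ref{h1} some $y\in X^+_k$ has $\delta(y)>0$. Repeating this contradicts Proposition \ref{terminate}.
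\end{proof}

\subsection{Koll\'ar's condition}

The next lemma uses lifting to characteristic $0$, a method applied to log del Pezzo surfaces in \cite{CTW17,ABL22}. The inseparable configuration at the end of its proof is that of Bernasconi's surface \cite{Ber21}.

\begin{lemma}\label{three}
Let $p=3$, and let $x$ be of type $(3,3,3)$, or of type $(2,3,3)$ with index divisible by $3$. In case {\rm(II)} of Proposition \ref{rescale} we have $c_x=\sum_{y\in\Spec A}c_y$.
\end{lemma}

\begin{proof}
Since $G=G'$ is normal, so is $A$, and $W$ is a klt del Pezzo surface. Let $Y$ be its minimal resolution, and let $\Sigma$ be the union of $H$ and the exceptional curves. Along $H$, the surface $W$ has the same toric singularities and the same $H^2$ as the projective cone $\Proj G[t]$. So on $Y$ the curve $H$ carries three chains, dual to the branches of $x$. Its self-intersection is $b-3$, where $-b\le-2$ is that of the central curve of $x$.

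\emph{A sufficient condition.} Blow up some nodes of $\Sigma$ and general points of $H$, and replace $\Sigma$ by its strict transform. Suppose that $Y$ now has a $\PP^1$-fibration whose general fibre $F$ meets $\Sigma$ transversally in three points. Then $\Omega_Y^1(\log\Sigma)|_F$ is an extension of $\cO(1)$ by $\cO$, and $\omega_Y|_F=\cO(-2)$. By Serre duality $H^2(T_Y(-\log\Sigma))=0$. Also $H^2(\cO_Y)=0$, so $(Y,\Sigma)$ lifts to characteristic $0$, together with the $(-1)$-curves that we introduced.

Contracting the lifted curves gives a klt del Pezzo surface $W_0$ in characteristic $0$. It has the same resolution graphs as $W$, and an ample curve $H_0$ with $K_{W_0}\sim_\Q-(1+a)H_0$. The cone $\Spec\bigoplus_n H^0(W_0,nH_0)$ is a locally stable degeneration of $W_0\setminus H_0$ to a singularity with the graph of $x$. Koll\'ar's condition holds in characteristic $0$ \cite[Theorem 7.20]{Kol13}. So Lemma \ref{defect}, whose proof does not use $p>0$, gives $c_x=\sum c_y$.

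\emph{Finding the fibration.} If $b\ge3$, blow up $b-3$ points of $H$. Then $H$ is a fibre, and the horizontal part of $\Sigma$ consists of three sections.

If $b=2$ and $x$ has type $(2,3,3)$, the three possible graphs have indices $1$, $3$ and $5$. For index $3$ the chains on $H$ are $[2]$, $[3]$ and $[2,2]$. Then $H$ and the two adjacent $(-2)$-curves support a fibre. The horizontal part of $\Sigma$ consists of a section and a bisection, and the bisection is separable as $p=3$.

There remains $b=2$ and type $(3,3,3)$. Let $j$ be the number of branches $[2,2]$ of $x$. Negative definiteness gives $j\le2$, and $H$ carries $3-j$ chains $[2,2]$. Blow up the nodes of $2-j$ of these chains. The curves meeting $H$ are now two $(-3)$-curves $G_1,G_3$ and a $(-2)$-curve $G_2$, which is followed by a $(-2)$-curve $G_2'$. The divisor $G_1+3H+2G_2+G_2'$ is a fibre. The only horizontal component of $\Sigma$ is the trisection $G_3$. If it is separable, we are done.

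\emph{The inseparable case.} Write $K_Y+\Delta\sim_\Q0$ for the pull-back of $K_W+H$. Then $\Delta$ is effective, is supported on $\Sigma$, and has coefficient $2/3$ along $G_3$. The pair $(Y,\Delta)$ is lc, and it is klt away from $H$.

Any two generators of a cubic field extension differ by a M\"obius transformation. So $(Y,\Delta)$ is crepant birational, over the base of the fibration, to
\[
\Big(\PP^1\times\PP^1,\ \tfrac23\Phi+\sum a_iF_i\Big),\qquad\sum a_i=\tfrac43,
\]
where $\Phi$ is the graph of Frobenius and the $F_i$ are fibres. Along $F_i$ this sub-pair is lc exactly when $a_i\le2/3$, and klt exactly when $a_i<2/3$. So $a_i=2/3$ for the fibre containing $H$, and $a_i<2/3$ for the others.

If $a_i<1/3$, all exceptional divisors over $F_i$ have negative coefficient. The fibre of $Y$ then consists of $F_i$ alone, and as it is not in $\Sigma$ we get $a_i=0$. So exactly two further fibres $F_1,F_2$ occur, both with coefficient $1/3$.

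Along these the pair is canonical, so $F_1$ and $F_2$ are the only vertical divisors there with positive coefficient. They are curves on $Y$, because $(Y,\frac23G_3)$ is terminal. They are disjoint from the rest of $\Delta$, so by adjunction they are $(-3)$-curves. Of these two curves, $2-j$ were detached from the chains at infinity by our blow-ups. Hence $W\setminus H$ has $j$ points with graph $[3]$, and its other singularities are Du Val. All indices divide $3$, so \eqref{values} gives $c_x=\sum c_y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(2)]
Let $T$ be the germ of $X_k$ at a closed point $x$.

\emph{Step 1: tame covers.} Write the index of $X$ at $x$ as $rp^e$ with $p\nmid r$. The cyclic cover $\widetilde X$ of degree $r$ defined by $\omega_X^{[p^e]}$ is \'etale over $T\setminus\{x\}$. It is locally stable, and its index is a power of $p$. Each $\omega_X^{[m]}$ is a summand of the push-forward of $\omega_{\widetilde X}^{[m]}$, so it is enough to treat $\widetilde X$. If the index of $T$ is prime to $p$, then $\widetilde X_k$ has index one. As $\widetilde X$ is CM by part (1), it is then Gorenstein, and Koll\'ar's condition holds.

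\emph{Step 2: $p$ is odd.} By Step 1, Corollary \ref{easy} and Section \ref{ss:types}, a failure can occur only if $p=3$ and $x$ is as in Lemma \ref{three} or of type $(2,3,6)$. The cover of Step 1 reduces the last case to $(3,3,3)$.

Suppose that the condition fails at a point $x$ as in Lemma \ref{three}, and apply Proposition \ref{rescale}. In case (I), the weighted blow-up of $P$ has a smooth exceptional family of rational curves, along which the toric singularities are constant. So $P$ has the same graph as $x$. It is the only singular point specialising to $x$, and Lemma \ref{defect} gives $\delta_m(x)=0$.

So we are in case (II), where Lemmas \ref{defect} and \ref{three} give $\delta_m(x)=\sum_y\delta_m(y)$. The condition therefore fails at some point $y$ of $X^+$. This point is klt, so it is again as in Lemma \ref{three}. Repeating this contradicts Proposition \ref{terminate}.

\emph{Step 3: $p=2$.} By Step 1 we may assume that the index of $X$ is a power of $2$. Then $X_K$ has index at most $2$, and Lemma \ref{defect} gives $\delta_m(x)=c_x(m)$. In particular $c_x$ takes non-negative integer values. We are done if $T$ has index at most $2$, or if Corollary \ref{easy} applies. The remaining germs are of type $(2,4,4)$, of type $(2,2,n)$, or folds.

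For $(2,4,4)$ we have $c_x(3)=c_x(2)\le0$ by \eqref{values}, so $c_x=0$.

In the other two cases, a fold with smooth normalisation is a hypersurface, so we may assume that $\bar T$ is singular. Let $E_1,\dots,E_r$ be the chain of the minimal resolution which starts at the central curve and follows the branch of determinant $n$, respectively starts at $\widetilde C$. Let $-b_i$ be the self-intersections and $a_i$ the log discrepancies. Then
\[
b_ia_i=a_{i-1}+a_{i+1},
\]
where $a_{r+1}=1$, and $a_0=1+a_1$, respectively $a_0=0$. Let $\Delta$ be the exceptional part of the crepant boundary. Summing these relations gives $(K+\widetilde C)\cdot\Delta\equiv a_r$ modulo $\Z$. Hence $c_x(2)\equiv-a_r$ modulo $\Z$. As $c_x(2)$ is an integer, $a_r=1$, and so $\Delta=0$. Thus $T$ is Du Val and $c_x=0$.
\end{proof}

\section{Stable reduction and properness}\label{sec:red}

\subsection{A uniform bound for log canonical models}

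\begin{setting}\label{set:lc}
Let $(X,D)$ be a geometrically integral and geometrically lc projective surface pair over $K$. Assume that $D$ is reduced and that $K_X+D$ is ample of volume $v$. Assume also that there is a log resolution which remains one over $\bar K$.

For a finite extension $L/K$, let $\cX_L$ be the model of $(X_L,D_L)$ given by Proposition \ref{lcmodel}. Write its special fibre as $\sum e_iS_i$, and put
\[
\cA=K_{\cX_L}+\mathcal D+\sum(1-e_i)S_i.
\]
For sufficiently divisible $m$, let $V=H^0(X,m(K_X+D))$. Viewing $s\in V_L$ as a rational section of $m\cA$, put
\[
w_L(s)=\min_i\frac{\ord_{S_i}(s)}{e_i},\qquad\Lambda_L=\{s\in V_L:w_L(s)\ge0\}.
\]
\end{setting}

Since the model is lc, an element of $\Lambda_L$ is a section of $m(K+\mathcal D)$ on every normal model of $X_L$.

We use the theorems of Alexeev \cite{Ale94} and Hacon--Kov\'acs \cite{HK19} on stable surface pairs over algebraically closed fields, with coefficients in a fixed DCC set. Their volumes satisfy the DCC, and for a fixed volume a fixed multiple of the log canonical divisor is very ample.

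\begin{proposition}\label{bounded}
There is an $m$, with $m(K_X+D)$ very ample, such that the following hold for every $L$.
\begin{enumerate}
\item For each $i$, the function $w_L$ takes every value in $\frac1{e_i}\Z$.
\item Let $\cZ$ be the closure of $X_L$ in $\PP(\Lambda_L)$. Then $\cX_L\dashrightarrow\cZ$ is a local isomorphism at the generic point of each $S_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
All implied constants below are independent of $L$.

The restriction $\cA_i=\cA|_{S_i^\nu}$ is the ample log canonical divisor of an lc pair with standard coefficients. Put $v_i=\cA_i^2$, so that $\sum e_iv_i=v$. By the DCC, the $v_i$ lie in a finite set and $\sum e_i$ is bounded. So $r\cA_i$ is very ample for some fixed $r$.

Take as a flag a general curve in $|r\cA_i|$ and a general point on it. The Okounkov body $P_i$ of $\cA_i$ is convex of area $v_i/2$ \cite{LM09}, and it lies in $[0,1]\times[0,rv_i]$. Therefore
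\begin{equation}\label{upper}
\#(mP_i\cap\Z^2)\le m^2v_i/2+O(m).
\end{equation}

To a non-zero $s\in V_L$ we attach three data. The first is $\alpha=w_L(s)$. The second is the first index $i$ at which this minimum is attained. The third is the flag valuation of the restriction to $S_i^\nu$ of $\dv(s)-\alpha\sum e_jS_j$, which is a point of $mP_i\cap\Z^2$. Let $T_{\alpha,i}$ be the set of points obtained for given $\alpha$ and $i$.

If two sections have the same triple, then a combination of them with unit coefficients has a lexicographically larger one. Computing the length of $\Lambda_L/\pi_L\Lambda_L$, we get
\[
\sum_i\ \sum_{\alpha\in\frac1{e_i}\Z\cap[0,1)}\#T_{\alpha,i}=\dim V=m^2v/2+O(m).
\]
Together with \eqref{upper}, this gives $\#T_{\alpha,i}\ge m^2v_i/2-O(m)$ for every term. This proves (1) for large $m$.

A coset of a proper subgroup of $\Z^2$ contains at most $m^2v_i/4+O(m)$ points of $mP_i$. So the differences of elements of $T_{0,i}$ generate $\Z^2$. Let $Z_i\subset\cZ$ be the closure of the image of $S_i$. Counting the values of products of sections, we see that $Z_i$ is a surface with
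\[
\deg Z_i\ge2\operatorname{area}(\operatorname{conv}T_{0,i})\ge m^2v_i-O(m).
\]
On the other hand,
\[
m^2v=\deg\cZ_k=\sum_{S}e(S)\,[k(S):k(Z_S)]\deg Z_S.
\]
Here $S$ runs through the components of the special fibre of the normalisation of $\cZ$, $e(S)$ is the multiplicity of $S$, and $Z_S$ is its image.

The $S_i$ occur in this sum, and $\sum e_i\deg Z_i\ge m^2v-O(m)$. So for large $m$ each $S_i$ is birational to $Z_i$, and only the $S_j$ can lie over $Z_i$. For $j<i$, a section contributing to $T_{0,i}$ vanishes on $Z_j$ and not on $Z_i$, so $Z_i\ne Z_j$.

Thus $\cO_{\cX_L,S_i}$ is the normalisation of $\cO_{\cZ,Z_i}$, and the two rings have the same residue field. The ratio of sections contributing to $T_{1/e_i,i}$ and $T_{0,i}$ is a uniformiser of the first ring, and it lies in the second. By Nakayama's lemma the rings are equal.
\end{proof}

\subsection{Reduced special fibres}

Fix $m$ as in Proposition \ref{bounded}, with $n=\dim V\ge4$. Put $c=n-3$. A basis of $V_L$ embeds $X_L$ in $\PP^{n-1}_L$. The closures of $X_L$ and $D_L$ in $\PP^{n-1}_{R_L}$ are flat and have fixed Hilbert polynomials. So their ideal sheaves are $\ell$-regular, for some $\ell\ge n$ independent of $L$ and of the basis. Put $e=(c+1)\ell-n$.

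\begin{definition}
A \emph{test} over $L$ consists of:
\begin{itemize}
\item a basis $z_1,\dots,z_n$ of $V_L$;
\item forms $G_1,\dots,G_c,Q\in R_L[z]$ of degree $\ell$, such that the $G_j$ vanish on $X_L$ and $Q$ vanishes on $D_L$;
\item linear forms $\lambda_1,\dots,\lambda_n$ on $H^0(X_L,\cO(me))$ which take integral values on the monomials in $z$.
\end{itemize}
\end{definition}

The coordinates identify $\omega_{\PP^{n-1}}$ with $\cO(-n)$. Contraction with $dG_1\wedge\dots\wedge dG_c$, followed by multiplication by $Q$, defines a map $\theta\colon\omega_{X_L}(D_L)\to\cO_{X_L}(e)$. The \emph{functionals} of the test are $\varphi_j=\lambda_j\circ\theta^{m}\in V_L^*$. Its \emph{module} is
\[
M=\{s\in V_L:\varphi_j(s)\in R_L\text{ for all }j\}.
\]
A test over $L$ is also a test over any finite $L'/L$, with module $M\otimes R_{L'}$.

\begin{lemma}\label{tests}
\begin{enumerate}
\item For every test over $L$ we have $\Lambda_L\subset M$.
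\item For every $L$ there is a test over $L$ such that $z$ is a basis of $\Lambda_L$ and $M\subset\pi_L^{-m}\Lambda_L$.
\item There is a $b$ such that $\pi^b\Lambda_K\otimes R_L\subset\Lambda_L\subset\pi^{-b}\Lambda_K\otimes R_L$ for all $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\cZ$ be the closure of $X_L$ in the coordinates $z$, and let $\bar\cZ$ be its normalisation. The Koszul complex of the $G_j$ maps to $\cO_\cZ$. Dualising gives a map $\omega_\cZ=\mathcal Ext^c(\cO_\cZ,\omega_{\PP})\to\cO_\cZ(c\ell-n)$, which is generically the contraction above. Composing with the trace and with $Q$, we extend $\theta$ to
\[
\omega_{\bar\cZ}(\mathcal D)\to\cO_\cZ(e).
\]
An element $s\in\Lambda_L$ is a section of $m(K_{\bar\cZ}+\mathcal D)$. Checking in codimension one, we see that $\theta^{m-1}(s)$ is a section of $\omega_{\bar\cZ}(\mathcal D)((m-1)e)$. Hence $\theta^m(s)\in H^0(\cZ,\cO(me))$. By regularity it is given by a form with integral coefficients, so $\varphi_j(s)\in R_L$.

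(2) Take a basis of $\Lambda_L$. By Proposition \ref{bounded}, $\cZ$ is regular at the generic points of the $S_i$. Choose the $G_j$ to generate its ideal at these points, and choose $Q$ not vanishing at them. Then $\theta$ is an isomorphism there.

The module $\theta^m(V_L)\cap H^0(\cZ,\cO(me))$ is a direct summand of $H^0(\cZ,\cO(me))$ of rank $n$. Choose the $\lambda_j$ to restrict to a basis of its dual. If $s\in M$, then $\theta^m(s)$ is regular on $\cZ$. So $s$ is a section of $mK_{\cX_L}$ at each $S_i$, and $w_L(s)\ge-m$.

(3) The second inclusion follows from (2) over $K$ and (1) over $L$. For the first, let $(Y,\Delta)$ be the log resolution of Setting \ref{set:lc}, where $\Delta$ is the strict transform of $D$ plus the reduced exceptional divisor. Then $V=H^0(Y,\Omega^2_Y(\log\Delta)^{\otimes m})$.

Cover a regular proper model of $Y$ by finitely many affines $\Spec B$ on which the closures of the components of $\Delta$ are principal. There is a $b'$ such that, on each of them, the elements of $\pi^{b'}\Lambda_K$ are $B$-linear combinations of products of $2m$ forms $dg$ or $d\log g$ with $g\in B$.

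The DVR $\cO=\cO_{\cX_L,S_i}$ contains one of the rings $B$. The forms $dg$ and $\pi_L\,d\log g$ come from $\Omega^1_{\cO/R_L}$, and $\Omega^2_{\cO/R_L}$ maps to $\omega_{\cO/R_L}$. So $w_L\ge-3m$ on $\pi^{b'}\Lambda_K$, and we can take $b=b'+3m$.
\end{proof}

\begin{theorem}\label{reduced}
In Setting \ref{set:lc}, the special fibre of $\cX_L$ is reduced for some finite $L/K$.
\end{theorem}

\begin{proof}
Fix a basis of $\Lambda_K$. Consider the tests, over all finite extensions, whose basis $z$ is obtained from it by a matrix $g$ such that $\pi^bg$ and $\pi^bg^{-1}$ are integral. By Lemma \ref{tests}(3), these include all the tests of Lemma \ref{tests}(2).

Such a test is described by finitely many integral parameters: the entries of $\pi^bg^{\pm1}$, the coefficients of the $G_j$ and $Q$, and the values of the $\lambda_j$ on monomials. The conditions on these parameters are polynomial equations over $K$. So these tests are the $\bar K$-points of an affinoid space. The determinant of $(\varphi_1,\dots,\varphi_n)$ in the fixed basis is a polynomial in the parameters. By the maximum modulus principle \cite[6.2.1]{BGR}, its absolute value attains a maximum.

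Let $L$ be a finite extension over which a maximising test is defined, and let $M$ be its module. For any finite $L'/L$, compare this test with the one given by Lemma \ref{tests}(2) over $L'$. We find that
\begin{equation}\label{colength}
\Lambda_{L'}\subset M\otimes R_{L'}\quad\text{has colength at most $mn$ over }R_{L'}.
\end{equation}

Take $L'=L(\varpi)$ with $\varpi^q=\pi_L$ and $p\nmid q$. This extension is tame, so the normalised base change of $\cX_L$ is crepant and equals $\cX_{L'}$. Hence $w_{L'}=qw_L$ on $V_L$. Decomposing into eigenspaces of the Galois group, we get
\[
\Lambda_{L'}=\Lambda_L\oplus\bigoplus_{j=1}^{q-1}\varpi^{-j}\{w_L\ge j/q\},\qquad
M\otimes R_{L'}=M\oplus\bigoplus_{j=1}^{q-1}\varpi^{-j}\pi_LM .
\]
Suppose that some $e_i>1$. By Proposition \ref{bounded}(1) there is an $s$ with $w_L(s)=1/e_i$. For $q\ge e_i$, the summand $j=1$ shows that $s\in\pi_LM$. Then every $j$ with $q/e_i<j<q$ contributes to the colength. This contradicts \eqref{colength} for large $q$.
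\end{proof}

\subsection{Gluing}

For $p>5$, gluing of stable families is treated in \cite{Pos21,Pos21b}. The following direct argument works for all $p$.

\begin{proof}[Proof of Theorem \ref{reduction}]
\emph{Uniqueness.} Let $X$ be a stable family. By Lemma \ref{inv}, its normalisation $(\bar X,\bar D)$ is the model of Proposition \ref{lcmodel}. As $X$ is $(S_2)$ and is normal at the generic points of $X_k$, we have
\[
H^0(X,mK_X)=H^0(X_K,mK_{X_K})\cap H^0(\bar X,m(K_{\bar X}+\bar D)).
\]
So $X_K$ determines $X$.

\emph{Step 1: the normalisation.} Let $X_K$ be a stable surface with conductor $D_K$. Extend $K$ so that each component of the normalisation $(\bar X_K,\bar D_K)$ is as in Setting \ref{set:lc}, and so that the different on $\bar D_K^\nu$ is supported on rational points. By Theorem \ref{reduced} and Lemma \ref{inv}, after a further extension there is a normal projective model $(\bar X,\bar D)$ such that $\bar X_k$ is reduced, $(\bar X,\bar D+\bar X_k)$ is lc, and $K_{\bar X}+\bar D$ is ample. At the generic points of $\bar D_k$, both $\bar X$ and $\bar D$ are smooth over $R$ by \cite[Theorem 2.31]{Kol13}.

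Let $\Gamma$ be the normalisation of $\bar D$. By adjunction, $(\Gamma,\Diff+\Gamma_k)$ is lc with ample log canonical divisor. It is thus determined by its generic fibre, so the gluing involution extends to $\Gamma$. Let $\Gamma\to N$ be the quotient by the involution, or the relative Frobenius on the components where the node is inseparable.

\emph{Step 2: pinching.} Choose a closed subscheme $Z\subset N$, finite and surjective over $R$, with two properties. Its preimage contains the conductor of $\Gamma\to\bar D$, and its generic fibre contains the conductor of $N_K\to D_K$. Let $N_0$ be obtained from $N$ by pinching $Z$ to $\Spec R$. Then both $\bar D$ and $D_K$ map to $N_0$.

Let $X^*$ be the push-out of $\bar X\leftarrow\bar D\to N_0$ \cite{Fer03}, and let $X$ be its $(S_2)$-ification. The given surface $X_K$ maps to $X^*_K$, isomorphically in codimension one. So it is the generic fibre of $X$.

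At the generic points of $\bar D_k$, the map $\bar D\to N_0$ is flat of degree two, and the pinching commutes with reduction modulo $\pi$. Thus $X_k$ is reduced and at worst nodal in codimension one, and its normalisation is lc by adjunction. It remains to show that $K_X$ is $\Q$-Cartier. It is then ample, because its pull-back to $\bar X$ is.

\emph{Step 3: $K_X$ is $\Q$-Cartier.} We work near the fibre over a closed point of $X^*$. Let $\eta$ generate $m(K_{\bar X}+\bar D)$, with $m$ even. The norm of $\eta|_\Gamma$, or its square in the inseparable case, is an admissible generator $\sigma$ of $2m(K_\Gamma+\Diff)$.

Consider the sections along which $\Diff$ has coefficient $1$, and the smooth points of $\Gamma_k$ at which $\Diff|_{\Gamma_k}$ has coefficient $1$. The sections are disjoint, since $(\Gamma,\Diff+\Gamma_k)$ is lc. Multiplying $\sigma$ by a unit from $N$, we may assume that it has residue $1$ along all these sections and points. Write $\sigma=g\,\eta^2|_\Gamma$, where $g$ is a unit on $\Gamma$.

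At a node of the boundary of an lc surface pair, the residues of an even log pluricanonical form along the two branches agree. Hence $g$ descends to the nodal curve $\bar D_K$. So $g$ is a function on the $(S_2)$-ification $\bar D'$.

Suppose that a closed point of $\bar D_k$ has several preimages in $\Gamma$. The formal branches of $\bar X_k$ at this point are connected in codimension one, and each carries at most two boundary curves. So they form a chain joining two branches of $\bar D_k$. Comparing residues along the chain, we see that $g$ has the same value at the two preimages.

Thus $g=g_0(1+g_1)$, where $g_0$ is a unit on $\bar D$ and $g_1$ vanishes at the relevant closed points of $\bar D'$. The conductor of $\bar D'\to\bar D$ has finite colength, so $(1+g_1)^q$ lies in $\cO_{\bar D}$ for a large power $q$ of $p$. Lift $g^q$ to a unit $h$ on $\bar X$. The residue of $h\eta^{2q}$ is $\sigma^q$, which is admissible. Hence $h\eta^{2q}$ generates $\omega_X^{[2mq]}$.
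\end{proof}

\subsection{Properness of the moduli stack}

\begin{proof}[Proof of Theorem \ref{main}]
The construction of the stack follows \cite{Pat17} and \cite[Section 10]{BMP}, with Lemma \ref{inv} supplying inversion of adjunction at all primes. By \cite{HK19} there is an $r$ such that $rK$ is very ample on every stable surface of volume $v$. These surfaces are reduced and of fixed degree, so they lie in a Hilbert scheme of finite type over $\Z$.

Consider the open set where the fibres are CM, reduced and Gorenstein in codimension one. On it, Koll\'ar's condition and the condition $\cO(1)\simeq\omega^{[r]}$ are represented by a scheme of finite type \cite{Kol08}. On that scheme the locus of slc geometric fibres is constructible, by resolution of surfaces. It is stable under generisation by Lemma \ref{inv} and its analogue in characteristic $0$. So it is open. Dividing by the changes of coordinates, we see that $\M$ is an Artin stack of finite type with affine diagonal.

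The valuative criteria can be checked on complete DVRs with algebraically closed residue field. In residue characteristic $0$ they hold by \cite{Kol23}. In residue characteristic $p$, the uniqueness in Theorem \ref{reduction} shows that the diagonal is proper, hence finite.

By Theorem \ref{reduction}, a $K$-point of $\M$ extends to a stable family after a finite extension. If $p\ne2$, this family is a point of $\M$ by Theorem \ref{local}. This proves (1).

The index is not divisible by $4$ exactly when $\omega^{[2r']}$ is invertible, where $r'$ is the odd part of $r$. This is an open condition. To prove that the closure of this open substack is proper, it suffices to extend the $K$-points of the open substack itself. These extend, for every $p$, by Theorems \ref{reduction} and \ref{local}. This proves (2).
\end{proof}

\section{A counterexample in characteristic 2}\label{sec:ex}

We let two singular points on an inseparable double curve collide.

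\begin{proof}[Proof of Theorem \ref{example}]
Let $p=2$ and $R=k[[t]]$. In $\PP^3_R$, with coordinates $x,z,u,w$, let $D$ be the line $x=z=0$. Let $\bar X$ be the sextic
\[
x\varphi+Q=0,\qquad\varphi=u(u+tw)(u^3+w^3),
\]
where $Q\in(x,z)^2$ is a general sextic form over $k$. By Bertini's theorem $\bar X_k$ is smooth away from $D$. Along $D$ it is smooth where $\varphi\ne0$. Near the zeros of $\varphi$ we have $\dv(x)=2D$. So $2D$ is Cartier.

All zeros of $\varphi$ lie in the chart $w=1$. Near them, $(du\wedge dz)^2/\big(x(\varphi+\partial_xQ)^2\big)$ generates $2(K_{\bar X}+D)$, and its residue is a unit times $(du)^2/\varphi$. Thus $\Diff_D=\frac12\dv\varphi$. The coefficients on the special fibre are at most $1$, so $(\bar X_k,D_k)$ is lc.

We have $K_{\bar X}=\cO(2)$ and $(K_{\bar X}+D)\cdot D_k=-2+\frac52=\frac12$. Hence $K_{\bar X}+D$ is ample, of volume $24+2+\frac12=\frac{53}2$.

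Let $X$ be obtained from $\bar X$ by pinching $D$ along its relative Frobenius. This map is flat of degree two. So $X$ is CM, the pinching commutes with base change, and the fibres are demi-normal. A residue $f\,(du)^m$ is admissible exactly when $f$ is a function of $u^2$. The square of a local generator of $2(K_{\bar X}+D)$ is therefore admissible. So $4K_X$ is Cartier and $X$ is a stable family.

On a fibre, $\omega^{[2]}$ is invertible at a point of the double curve exactly when $\varphi$ has even order there. At $u=0$ this order is $1$ on the generic fibre and $2$ on the special fibre. So $X_K$ has index $4$. If $\omega_X^{[2]}$ commuted with base change, it would be invertible at the closed point $u=0$, and hence along the whole section $u=0$. This is false, so Koll\'ar's condition fails.

The same argument applies after any extension of $R$. By uniqueness of stable families, $X_K$ has no limit in $\overline{\mathcal M}_{2,53/2}$.
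\end{proof}

\end{document}
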